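# Quantum diffusion in the random Lorentz gas

Claude

*Autonomous unpublished manuscript*

**Abstract.** A quantum particle moves in $\mathbb R^d$, $d\ge2$, among Poisson scatterers of density $\varepsilon$. The scatterers are compactly supported, have arbitrary strength and sign, and may have hard cores. We prove that the linear Boltzmann equation with the full quantum cross section describes the motion in a typical configuration up to times $\varepsilon^{-1-\kappa}$, a power beyond the kinetic time. The error is a power of $\varepsilon$. As a consequence we derive the heat equation from the quantum Lorentz gas, in particular for hard spheres.

## 1. Introduction

### 1.1 The model

Let $H_0=-\frac12\Delta$, $P=-i\nabla$ and $e_p(x)=e^{ip\cdot x}$. Inner products are antilinear in the first argument.

A *scatterer* consists of a compact, possibly empty, hard core $K\subset B(0,1)$ with connected complement, and a bounded real potential $V$ with compact support in $B(0,1)$. For a locally finite $\omega\subset\mathbb R^d$ put
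$$\Omega_\omega=\mathbb R^d\setminus\bigcup_{y\in\omega}(K+y),\qquad W_\omega=\sum_{y\in\omega}V(\cdot-y).$$
Consider $H_0+W_\omega$ on the boundedly supported $u\in H^1_0(\Omega_\omega)$ with $\Delta u\in L^2(\Omega_\omega)$, and let $H_\omega$ be a self-adjoint extension. If $V\ge0$ it is unique and is the usual Dirichlet operator. In general any measurable choice is allowed. Functions on $\Omega_\omega$ are extended by zero.

Let $\omega$ be a Poisson process of intensity $\varepsilon$, and set
$$\psi_t=U_\omega(t)\psi=e^{-itH_\omega}1_{\Omega_\omega}\psi .$$

Let $\varphi_p=e_p+(\text{outgoing wave})$ be the scattering solution for one scatterer at the origin. The on-shell $T$-matrix is
$$\mathcal T(q,p)=-\langle e_q,[H_0,\vartheta]\varphi_p\rangle,\qquad |q|=|p|,$$
where $\vartheta$ is smooth, vanishes on $B(0,1)$ and equals $1$ near infinity. It does not depend on $\vartheta$, and it equals $\langle e_q,V\varphi_p\rangle$ when $K=\emptyset$. The backward Boltzmann generator is $\mathcal L=p\cdot\nabla_X+\mathcal C$, with
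$$\mathcal Ca(X,p)=(2\pi)^{1-d}\int|\mathcal T(q,p)|^2\,\delta\big(\tfrac{q^2}2-\tfrac{p^2}2\big)\,\big(a(X,q)-a(X,p)\big)\,dq .$$
We write $\operatorname{Op}(a)$ for the Weyl quantization of $(x,p)\mapsto a(\varepsilon x,p)$.

### 1.2 Results

**Theorem 1 (Boltzmann equation beyond the kinetic time).** For each $d\ge2$ there are $\kappa>0$ and $N\in\mathbb N$, depending only on $d$, with the following property. For every scatterer and every compact rotation-invariant set $\mathcal A\subset\mathbb R^d\setminus\{0\}$ there is a constant $C$ such that
$$\mathbb E\,\Big|\langle\psi_t,\operatorname{Op}(a)\psi_t\rangle-\langle\psi,\operatorname{Op}(e^{\varepsilon t\mathcal L}a)\psi\rangle\Big|\le C\varepsilon^{1/20}\|a\|_{C^N}$$
for all $0<\varepsilon<1$, all $0\le t\le\varepsilon^{-1-\kappa}$, all deterministic unit vectors $\psi$ with $\operatorname{supp}\hat\psi\subset\mathcal A$, and all $a$ supported in $\mathbb R^d\times\mathcal A$.

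The absolute value is inside the expectation, and there is no average over time.

**Corollary 2 (kinetic limit in probability).** Let $\psi^\varepsilon$ be unit vectors whose Wigner measure $\mu_0$ is a probability measure with $\mu_0\{p=0\}=0$. For all $T\ge0$ and $a\in C_c^\infty(\mathbb R^{2d})$,
$$\langle\psi^\varepsilon_{T/\varepsilon},\operatorname{Op}(a)\psi^\varepsilon_{T/\varepsilon}\rangle\longrightarrow\int e^{T\mathcal L}a\,d\mu_0\quad\text{in probability.}$$

Call a speed $k>0$ *regular* if $\mathcal T(\cdot,p)\not\equiv0$ for every $p$ with $|p|=k$. If $V=0$ and $K$ has positive volume, every speed is regular (§8). At a regular speed, let $\mathbf D(k)$ be the symmetric part of the average of $p\otimes(-\mathcal C)^{-1}p$ over the sphere $|p|=k$. This is the Green–Kubo matrix, and it is positive definite.

**Theorem 3 (heat equation).** Assume that almost every speed is regular. Let $\psi\in L^2(\mathbb R^d)$ be any unit vector, and let $T=T(\varepsilon)\to\infty$ with $T\le\varepsilon^{-\kappa}$. For every bounded continuous $f$,
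$$\int f\Big(\frac{\varepsilon x}{\sqrt T}\Big)|\psi_{T/\varepsilon}(x)|^2dx\longrightarrow\int\big(e^{\nabla\cdot\mathbf D(|p|)\nabla}f\big)(0)\,|\hat\psi(p)|^2\frac{dp}{(2\pi)^d}\quad\text{in probability.}$$

A quantitative phase-space version is (8.1) below.

### 1.3 Previous work

For the classical Lorentz gas, the Boltzmann limit is due to Gallavotti and Spohn and, for typical configurations, to Boldrighini, Bunimovich and Sinai [BBS]. Lutsko and Tóth [LT] reached diffusive times.

For the quantum gas at low density, the best results I know are those of Eng and Erdős [EE] and Mikkelsen [Mi]. Both theorems are for $d=3$ and a smooth potential small enough for the Born series to converge. Both give convergence of expectations at times $O(\varepsilon^{-1})$. The paper [Mi] allows general Wigner measures and leaves the quenched limit to later work.

Diffusive times have been reached at *weak coupling*, where only the first Born approximation survives. After the kinetic limit [EY] and its self-averaging [Ch], Erdős, Salmhofer and Yau [ESY] derived the heat equation in expectation, and Hernández [He] gave another approach. Black, Drogin and Hernández [BDH] proved time-averaged diffusion with high probability on $\mathbb Z^d$; see also [Fu]. The recent manuscript [OA] announces absolutely continuous spectrum for the weakly disordered lattice model. It is not used here.

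For the low-density gas, the present paper adds four things:

* times beyond the kinetic scale, and the heat equation;
* scatterers of any strength, including hard cores and potentials with bound states;
* convergence in probability, with a rate;
* dimension two.

The exponent $\kappa$ is small and not optimized. I do not treat potentials with tails, which [EE, Mi] allow, or the limit $t\to\infty$ at fixed density.

### 1.4 Method

By the Mecke formula, the collision term in the Heisenberg equation is the effect of adding one scatterer to the medium. This effect is computable if the Green function near the added scatterer is close to the free one. That local statement replaces the usual expansion in collision histories.

The strategy for the local law follows [BDH]: an $L^p\to L^{p'}$ bound just above the kinetic energy scale, a Poincaré inequality, and a self-consistent equation. Their a priori bound is perturbative in the potential. Ours (§3) must handle clusters of strong scatterers, which can trap waves. It uses only the flux identity for each cluster, and no information about the interior of the cluster.

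## 2. Conventions and tools

Fix $\mathcal A$. Choose a compact interval $I\subset(0,\infty)$ and $\gamma\in C_c^\infty(I)$ equal to $1$ on $\{p^2/2:p\in\mathcal A\}$. Choose a radial $\beta\in C_c^\infty(\mathbb R^d\setminus\{0\};[0,1])$ equal to $1$ when $p^2/2$ is near $I$. Set
$$\rho=\varepsilon^{-\kappa},\qquad\eta=\varepsilon/\rho,\qquad R=\rho^3,\qquad L=\varepsilon^{-2},\qquad z=E+i\eta\quad(E\in I).$$

**We write $X\lesssim Y$ for $X\le C\rho^{C'}Y$, where the exponent $C'$ depends only on $d$.** Thus $\varepsilon\lesssim\eta$ and $\log(1/\varepsilon)\lesssim1$. We take $\kappa$ small compared with the reciprocals of the finitely many exponents that occur, and we may assume that $\varepsilon$ is small. *Negligible* means $O(\varepsilon^n)$ for every $n$. An event has *overwhelming probability* if its complement has negligible probability.

Until the end of §7 we replace $W_\omega$ by $\max(W_\omega,-W_0)$, with a constant $W_0\ge\|V\|_\infty$. This changes nothing if $V\ge0$.

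We use the following notation.

* $G_\omega(\zeta)=(H_\omega-\zeta)^{-1}1_{\Omega_\omega}$, and $G_0$ is the free resolvent. The default argument is $z$.
* The subscript $\bullet$ denotes the configuration $\{0\}$.
* $\Pi u=(u,\nabla u)$ and $\Pi_\omega=1_{\{\operatorname{dist}(\cdot,\omega)\ge2\rho\}}\Pi$.
* $\theta_\omega$ is the unit-scale mollification of $1_{\{\operatorname{dist}(\cdot,\omega)>5\rho/2\}}$. It vanishes within distance $2\rho$ of $\omega$ and equals $1$ beyond distance $3\rho$. We write $\theta_y=\theta_{\{y\}}$.
* $|f|_y=\|f\|_{L^2(B(y,R))}$.
* $\|f\|_{[q]}$ is the $\ell^q$ norm of the $L^2$ norms of $f$ on the unit lattice cubes. The operator norm from $[6/5]$ to $[6]$ is $|||\cdot|||$; it is at most the $L^2$ operator norm.
* $D_yF(\omega)=F(\omega+y)-F(\omega)$, where $\omega+y=\omega\cup\{y\}$.

The following facts are standard.

**(a) Resolvents.** $G_\omega$ equals its transpose. It satisfies the Ward identity $\operatorname{Im}G_\omega(\zeta)=(\operatorname{Im}\zeta)\,G_\omega^*G_\omega$, and $\int\|G_\omega(E+i\eta)f\|^2dE\le\pi\eta^{-1}\|f\|^2$. For bounded $\zeta$ at distance at least $s\in(0,1]$ from $[-W_0,\infty)$, the Combes–Thomas estimate holds uniformly in $\omega$:
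$$\|1_A\Pi G_\omega(\zeta)\Pi^*1_{A'}\|\le Cs^{-1}e^{-cs\operatorname{dist}(A,A')}.$$

**(b) The free resolvent.** For $E\in I$ and $0<s\le1$, the kernel of $G_0(E+is)$ is $O(|x|^{-(d-1)/2}e^{-cs|x|})$ for $|x|\ge1$. Its compression to a ball of radius $\lambda\ge1$ has norm $O(\lambda)$ [AH].

**(c) One scatterer.** The map $G_\bullet(\zeta):L^2_{\rm comp}\to H^1_{\rm loc}$ continues analytically from the upper half-plane across $(0,\infty)$, and the scattering matrix is unitary. This is black-box scattering theory [SZ], [DZ, Ch. 4]. Positive poles are excluded by Rellich's theorem and unique continuation, since $\mathbb R^d\setminus K$ is connected.

**(d) Poisson calculus** [LP, Chs. 4, 18, 20]. We use the Mecke formula $\mathbb E\sum_{y\in\omega}F(y,\omega)=\varepsilon\int\mathbb EF(y,\omega+y)\,dy$ and its version for pairs. If $F,F'$ and their differences are square integrable, then
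$$\operatorname{Var}F\le\varepsilon\int\mathbb E|D_yF|^2dy,\qquad\operatorname{Cov}(F,F')=\varepsilon\int\mathbb E\big[(\mathcal PD_yF)\,D_yF'\big]dy.\tag{2.1}$$
Here $\mathcal P$ is the average over $s\in[0,1]$ of the Mehler operators, which keep each point with probability $s$ and add an independent process of intensity $(1-s)\varepsilon$. We need only that $\mathcal P$ is a Markov operator preserving the law of $\omega$.

**Two identities.** Let $\vartheta$ be a smooth real cutoff with bounded derivatives. If $\vartheta$ vanishes on $B(y,1)$ for all $y\in\omega\triangle\omega'$, then applying $H_{\omega'}-\zeta$ to $\vartheta G_\omega f$ gives
$$G_{\omega'}=\vartheta G_\omega+G_{\omega'}(1-\vartheta)-G_{\omega'}[H_0,\vartheta]G_\omega.\tag{2.2}$$
If $1-\vartheta$ has compact support and $(H_\omega-\zeta)u=0$ near that support, then testing the equation with $(1-\vartheta^2)u$ gives the flux identity
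$$\operatorname{Im}\langle[H_0,\vartheta]u,\vartheta u\rangle=-(\operatorname{Im}\zeta)\int(1-\vartheta^2)|u|^2.\tag{2.3}$$

**Exceptional events.** Let $\|\psi\|=1$ and $\Lambda(y)=\varepsilon^{-C}\big(\int e^{-c\eta|x-y|}|\psi(x)|^2dx\big)^{1/2}$. By (a), and by (2.2) with a unit-scale cutoff, every configuration satisfies
$$|\Pi G_\omega\psi|_y+\|\Pi D_yG_\omega\psi\|\le\Lambda(y),\qquad\int\Lambda^2\le C\varepsilon^{-C(d)}.\tag{2.4}$$
This majorant is deterministic. In the integrals $\int\mathbb E[\cdots]\,dy$ below, we may therefore discard a $y$-dependent event of negligible probability. We do so without further comment.

## 3. An a priori resolvent bound

**Proposition 3.1.** For each $x$ there is an event $\mathcal G_x$, of overwhelming probability uniformly in $x$, on which the following hold for all $E\in I$ and all $\omega'\supset\omega$ with at most two extra points.

1. Every ball of radius $R$ centred in $B(x,L)$ contains at most $\rho$ points of $\omega'$.
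2. If $\chi$ is the indicator of $\{a\in B(x,L):\operatorname{dist}(a,\omega')\ge\rho\}$, then $|||\chi\Pi G_{\omega'}(z)\Pi^*\chi|||\lesssim1$.

We need two lemmas. The first is a matrix Chernoff bound, proved as in [AW].

**Lemma 3.2.** Let $Q$ be a cube and $J_Qf=(1_{B(y,\rho)}f)_{y\in\omega\cap Q}$. Let $A$ be a deterministic operator with $\sup_y\|1_{B(y,\rho)}A\|^2\le b$ and $\|A\|_{HS}^2\le\varepsilon^{-C}b$. With overwhelming probability,
$$\|J_QA\|^2\lesssim\varepsilon\|A\|^2+b.$$

*Proof.* Put $A_y=b^{-1}A^*1_{B(y,\rho)}A$, $Z=\sum_{y\in\omega\cap Q}A_y$ and $\bar Z=\mathbb EZ\le C\varepsilon\rho^db^{-1}A^*A$. Let $h(s)=\mathbb E\operatorname{Tr}(e^Z-1)$, computed at intensity $s\varepsilon$. By the Golden–Thompson inequality and $e^{A_y}-1\le2A_y$,
$$h'(s)=\varepsilon\int_Q\mathbb E\operatorname{Tr}(e^{Z+A_y}-e^Z)\,dy\le2\|\bar Z\|h(s)+2\operatorname{Tr}\bar Z.$$
Hence $h(1)\le2e^{2\|\bar Z\|}\operatorname{Tr}\bar Z$. Markov's inequality gives $\mathbb P(\|Z\|>2\|\bar Z\|+\rho)\le Ce^{-\rho}\operatorname{Tr}\bar Z$. ∎

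The second lemma says that, seen from outside, a source is controlled by the power it radiates. It is in the spirit of the exterior estimates of Burq and of Cardoso and Vodev [CV].

**Lemma 3.3.** Let $\zeta=E+is$ with $E\in I$ and $0<s\le1$. Let $g\in L^2$ be supported in $B(0,2r)$ with $r\ge1$, and put $q^2=\operatorname{Im}\langle g,G_0(\zeta)g\rangle$. There are $h^\pm\in H^2$, compactly supported in $B(0,40r)$, such that
$$g^+=g-(H_0-\zeta)h^+,\qquad g^-=g-(H_0-\bar\zeta)h^-$$
satisfy $\|g^\pm\|\le Cr^{d/2}q+C_nr^{-n}\|g\|$ for every $n$.

*Proof.* Fix $x$ with $|x|\ge20r$. Let $\phi(p)$ be a smooth angular cutoff, equal to $1$ when the angle between $p$ and $x$ is at most $\pi/3$, and to $0$ when it is at least $2\pi/3$. As Fourier multipliers,
$$G_0=G_0(1-\beta)+G_0\beta(1-\phi)+G_0^*\beta\phi+2i(\operatorname{Im}G_0)\beta\phi.$$

For $|y|\le2r$, the kernels of the first three terms at $x-y$ are $O(r^{-n})$, together with their gradients. For the first term this holds because its symbol is smooth of order $-2$. For the other two, write $G_0=i\int_0^\infty e^{-it(H_0-\zeta)}dt$. The phase gradients $x-y\mp tp$ have size at least $c(|x|+t)$ on the respective supports, so we can integrate by parts in $p$.

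For the last term use Cauchy–Schwarz in $p$ and $\int\beta^2\operatorname{Im}(p^2/2-\zeta)^{-1}dp\le C$. Altogether,
$$|\Pi G_0g(x)|\le Cq+C_nr^{-n}\|g\|\qquad(|x|\ge20r).$$
Take $\vartheta=0$ on $B(0,20r)$ and $\vartheta=1$ outside $B(0,30r)$, and set $h^+=(1-\vartheta)G_0g$. Then $g^+=[H_0,\vartheta]G_0g$ has the required bound. To obtain $h^-$, apply this to $\bar g$ and conjugate. ∎

*Proof of Proposition 3.1.* By (2.2) and (a), we may delete all points outside $B(x,3L)$ at negligible cost. By a net argument we may fix $E$.

Let $\ell\asymp\varepsilon^{-1/(2d)}$ be a power of $2$. A ball of radius $10d\ell$ contains $O(\varepsilon^{1/2})$ points on average. Given $n$, there is therefore $n_0$ such that, with probability $1-O(\varepsilon^n)$, every such ball contains at most $n_0$ points of $\omega'$. This gives part 1. We work on this event. The final bound will not depend on $n_0$ once $\varepsilon$ is small.

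We first work at $z_0=E+i\eta_0$, where $\eta_0=\varepsilon\rho^{C_0}$ and $C_0=C_0(d)\ge1$ is chosen in Step 1.

**Step 1: the free resolvent between scatterers.** Let $\eta_0\le s\le1$ and $G_0=G_0(E+is)$. A *Whitney pair of scale $\lambda$* is a pair of dyadic cubes of side $\lambda$ that do not touch but whose parents do. Each cube belongs to $O(1)$ such pairs. By (b), the scales $\lambda>\rho/\eta_0$ are negligible throughout this step.

By (b), the part of $G_0$ on the Whitney pairs of scale $\lambda\ge1$ has norm $O(\lambda)$ on $L^2$, and $O(\lambda^{-1/2})$ from $[1]$ to $[\infty]$. The part on equal or touching unit cubes is bounded on $L^2$. Interpolating and summing over scales, as in the Stein–Tomas argument, gives
$$|||G_0|||\lesssim1.\tag{3.1}$$

Let $Jf=(1_{B(y,\rho)}f)_{y\in\omega'}$. Call two points *near* if they lie in equal or touching dyadic cubes of side $\ell$. Let $\Gamma$ be the block matrix $JG_0J^*$ with the near blocks deleted. The remaining pairs of points are partitioned by the Whitney pairs $(Q,Q')$ of scales $\lambda\ge\ell$.

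Fix such a pair with $\lambda\le\rho/\eta_0\le1/\varepsilon$. Let $A$ be $G_0$ restricted to the $2\rho$-neighbourhoods of $Q$ and $Q'$, and let $\chi_y=1_{B(y,2\rho)}$. By (b),
$$\|A\|\le C\lambda,\qquad\|\chi_yA\|^2+\|A\chi_{y'}\|^2\lesssim\lambda,\qquad\|\chi_yA\chi_{y'}\|^2\lesssim\lambda^{1-d}.$$
Lemma 3.2 gives, with overwhelming probability,
$$\|AJ_{Q'}^*\|^2\lesssim\lambda,\qquad\sup_y\|1_{B(y,\rho)}AJ_{Q'}^*\|^2\lesssim\varepsilon\lambda+\lambda^{1-d}.$$
For the supremum we apply the lemma to $A^*\chi_y$, with $y$ in a unit net. The same bounds hold with $Q$ and $Q'$ exchanged.

The processes in $Q$ and $Q'$ are independent. We may thus apply the lemma a second time, conditionally on $\omega\cap Q'$ (compare [Tr]). This gives
$$\|J_QAJ_{Q'}^*\|^2\lesssim\varepsilon\lambda+\lambda^{1-d}.$$
The rows and columns of the two extra points obey the same bound, wherever those points lie. Summing over scales,
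$$\|\Gamma\|\lesssim(\varepsilon/\eta_0)^{1/2}+\ell^{-1/2},$$
with an exponent independent of $C_0$. We fix $C_0$ large, and then $\kappa$ small, so that $\|\Gamma\|\le\rho^{-d-1}$. We require this for all $s=2^j\eta_0\le1$.

Each row of $JG_0J^*$ has at most $\rho$ near blocks, each of norm $\lesssim1$. Hence $\|JG_0J^*\|\lesssim1$. By the Ward identity and (3.1),
$$\|JG_0(E+is)\|+\|G_0(E+is)\|_{[6/5]\to L^2}\lesssim s^{-1/2}.$$
Telescoping $G_0(E+is)-G_0(E+2is)=-is\,G_0(E+is)G_0(E+2is)$ yields
$$\|JG_0(z_0)\|_{[6/5]\to L^2}\lesssim1.\tag{3.2}$$

**Step 2: clusters.** Put $r(k)=r_0^{(4d+3)^{k-1}}$, where $r_0$ is defined by $r(2n_0)=\rho/100$. Thus $r_0$ grows like a positive power of $1/\varepsilon$.

Start with singleton clusters, and give a cluster of $k$ points the radius $r(k)$. Whenever two clusters have centres and radii with $|y_i-y_j|<\max(r_i,r_j)^{4d+2}$, merge them and keep one of the centres. The new ball contains both old ones. No cluster ever exceeds $n_0$ points, because the first to do so would lie in a ball of radius $\rho/100$.

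At the end, the scatterers of cluster $j$ lie in $B(y_j,r_j)$, and
$$r_0\le r_j\le\rho/100,\qquad|y_i-y_j|\ge\max(r_i,r_j)^{4d+2}\quad(i\ne j).\tag{3.3}$$
In particular the balls $B_j=B(y_j,40r_j)$ are disjoint.

**Step 3: the bound at $z_0$.** Write $G_0=G_0(z_0)$. Let $f$ be supported at distance at least $\rho/2$ from $\omega'$, so that $f=0$ on every $B_j$. Put $u=G_{\omega'}(z_0)f$.

Let $0\le\vartheta_j\le1$ vanish on $B(y_j,r_j)$ and equal $1$ outside $B(y_j,2r_j)$. Put $g_j=[H_0,\vartheta_j]u$. Then $\sum\|g_j\|^2\le C\eta_0^{-2}\|f\|^2$, and
$$\Big(\prod_j\vartheta_j\Big)u=G_0f+\sum_jG_0g_j.$$
The wave incident on cluster $j$ is $f_j=G_0f+\sum_{i\ne j}G_0g_i$. It solves $(H_0-z_0)f_j=0$ in $B_j$.

Let $a_j=\|f_j\|_{L^2(B_j)}$, and let $q_j$ and $g_j^\pm$ be as in Lemma 3.3. The flux identity (2.3) gives $\operatorname{Im}\langle g_j,f_j+G_0g_j\rangle\le0$. Also $\langle g_j,f_j\rangle=\langle g_j^-,f_j\rangle$. Therefore $q_j^2\le\|g_j^-\|a_j$. Using Lemma 3.3 first for $g_j^-$ and then for $g_j^+$, we get
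$$b_j:=\|g_j^+\|\le Cr_j^da_j+\delta\|g_j\|,\qquad\delta\text{ negligible}.$$

Outside $B_i$ we have $G_0g_i=G_0g_i^+$. By (b) and (3.3),
$$r_j^d\,\|1_{B_j}G_01_{B_i}\|\le Cr_j^d(r_ir_j)^{d/2}|y_i-y_j|^{-1/2}\le C/r_0\qquad(i\ne j).$$
Use this with Schur's test for near centres, and use $\Gamma$ for the others. We obtain
$$\|b\|_{\ell^2}\le C\rho^d\|JG_0f\|+C\big(n_0/r_0+\rho^d\|\Gamma\|\big)\|b\|_{\ell^2}+C\delta\eta_0^{-1}\|f\|.$$
The middle term can be absorbed, so $\|b\|_{\ell^2}\lesssim\|f\|_{[6/5]}$ by (3.2).

Outside $\bigcup B_j$ we have $u=G_0f+\sum G_0g_j^+$. Let $\chi'=1_{\{\operatorname{dist}(\cdot,\omega')\ge\rho/2\}}$. By (3.1) and the transpose of (3.2), $|||\chi'G_{\omega'}(z_0)\chi'|||\lesssim1$.

**Step 4: passing to $z$.** Write $G=G_{\omega'}$. By the Ward identity, $G(z_0)\chi'$ and $G(z_0)^*\chi'$ have norm $\lesssim\eta_0^{-1/2}$ from $[6/5]$ to $L^2$. We have
$$G(z)-G(z_0)=(z-z_0)\,G(z_0)\big[1+(z-z_0)G(z)\big]G(z_0).$$
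Since $\eta_0/\eta\lesssim1$, this gives $|||\chi'G(z)\chi'|||\lesssim1$.

To insert the derivatives, take $\zeta=-W_0-1$ and write
$$G(z)=G(\zeta)+(z-\zeta)G(\zeta)^2+(z-\zeta)^2G(\zeta)G(z)G(\zeta).$$
By (a), $\Pi G(\zeta)\Pi^*$ is bounded on each space $[q]$, and $\chi\Pi G(\zeta)(1-\chi')$ is negligible. Part 2 follows. ∎

We record two consequences of Proposition 3.1, the Ward identity and (a). On $\mathcal G_x$, every $f$ supported in $B(x,L/2)$ satisfies
$$\|\Pi G_{\omega'}f\|\lesssim\eta^{-1}\|f\|,\qquad\|\Pi_{\omega'}G_{\omega'}f\|_{[6]}\lesssim\eta^{-1/2}\|f\|.\tag{3.4}$$
If moreover $f$ is supported in a ball of radius $5R$, and at distance at least $\rho$ from $\omega'$, then
$$\|\Pi G_{\omega'}f\|\lesssim\eta^{-1/2}\|f\|,\qquad\|\Pi_{\omega'}G_{\omega'}f\|_{[6]}\lesssim\|f\|.\tag{3.5}$$

## 4. The effect of adding a scatterer

In §§4–5 we fix $E\in I$ and an arbitrary unit vector $\psi\in L^2$. Put
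$$u=G_\omega\psi,\quad v=\theta_\omega u,\quad w=\Pi_\omega u,\quad M_y=|w|_y+\eta^{-1/2}|\psi|_y,\quad S^2=\mathbb E\|u\|^2+\eta^{-1}.$$
By (a) and the energy estimate $\|\Pi u\|\le C(\|u\|+1)$,
$$\mathbb E\int M_y^2\,dy\lesssim S^2,\qquad S^2\le2\eta^{-2},\qquad\int_IS^2\,dE\le C\eta^{-1}.\tag{4.1}$$

Call $y\in\omega$ *isolated* if $B(y,3R)$ contains no other point of $\omega$. Let $\omega^c$ be the set of non-isolated points. Let $\mathbf 1_y$ be the indicator of the event $\omega\cap B(y,3R)=\emptyset$.

Suppose that $\mathcal G_y$ holds and that $\omega'$ is obtained by adding one or two points of $B(y,3R)$. The *cluster cutoff* is $\vartheta=\theta_{\mathfrak c}$, where $\mathfrak c$ consists of the points of $\omega'$ joined to an added point by steps of length at most $7\rho$ within $\omega'$. Then $1-\vartheta$ is supported within $R/2$ of the added points, and $\nabla\vartheta$ is supported at distance at least $2\rho$ from all of $\omega'$. By (2.2),
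$$u_{\omega'}=\vartheta u+G_{\omega'}(1-\vartheta)\psi-G_{\omega'}[H_0,\vartheta]u.\tag{4.2}$$

**Lemma 4.1.** On $\mathcal G_y$,
$$|w_{\omega+y}|_y\lesssim M_y,\qquad\int|D_yw|_x^2\,dx\lesssim\eta^{-1}M_y^2,\qquad\int|D_yw|_x^4\,dx\lesssim\eta^{-1/2}M_y^4.\tag{4.3}$$
Moreover,
$$\mathbb E\sum_{y\in\omega}|w|_y^2\lesssim\varepsilon S^2,\qquad\mathbb E\sum_{y\in\omega^c}|w|_y^2\lesssim\varepsilon^2S^2,\qquad\mathbb E\|(H_0-z)v\|^2\lesssim\varepsilon S^2.\tag{4.4}$$

*Proof.* Take $\omega'=\omega+y$. The function $\Pi_{\omega'}\vartheta u-w$ is supported in $B(y,R)$ and bounded by $C|w|$. Apply (3.4) and (3.5) to the last two terms of (4.2). This gives $\|D_yw\|\lesssim\eta^{-1/2}M_y$ and $\|D_yw\|_{[6]}\lesssim M_y$. Now (4.3) follows, using $\|f\|_{[4]}^4\le\|f\|_{[2]}\|f\|_{[6]}^3$.

In the same way, $|w_{\omega+y+y'}|_y\lesssim M_y+M_{y'}$ when $|y-y'|<3R$. The Mecke formulas give the first two bounds in (4.4). The third follows from $1\le\eta S^2$ and
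$$(H_0-z)v=\theta_\omega\psi+[H_0,\theta_\omega]u.\qquad∎\tag{4.5}$$

For either choice $\omega_0=\omega$ or $\omega_0=\omega+x$, define
$$F_x=\mathbf 1_x\,1_{B(x,2R)}\Pi_{\omega_0}G_{\omega_0}\Pi_{\omega_0}^*1_{B(x,2R)}.$$

**Lemma 4.2.** Always $\|D_yF_x\|\le\varepsilon^{-C}e^{-c\eta|x-y|}$. On $\mathcal G_x$ we have $\int\|D_yF_x\|^2dy\lesssim\eta^{-1/2}$. If $\omega_0=\omega$, then on $\mathcal G_y$ we also have $\int\|D_yF_x\|^2dx\lesssim\eta^{-1/2}$.

*Proof.* The first bound follows from (2.2) and (a), and it disposes of $|x-y|>L/2$. For $|x-y|\le5R$, Proposition 3.1 gives $\|D_yF_x\|\lesssim1$.

In the remaining range put
$$g(x,y)=g(y,x)=\|1_{B(x,2R)}\Pi_{\omega_0}G_{\omega_0}\Pi^*_{\omega_0}1_{B(y,2R)}\|.$$
Let $\omega'=\omega_0+y$, and let $\vartheta$ be the cluster cutoff of the point $y$. By (2.2), $D_yF_x$ is a compression of $-G_{\omega'}[H_0,\vartheta]G_{\omega_0}$. The factor from $B(x,2R)$ to $\operatorname{supp}\nabla\vartheta$ has norm at most $Cg(x,y)$. For the return factor, transpose it and apply (2.2) and Proposition 3.1 once more; its norm is $\lesssim g(x,y)$. Hence $\|D_yF_x\|\lesssim g(x,y)^2$.

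Solutions of $(H_0-z)h=0$ in $B(a,1)$ have the mean value property
$$h(a)=\int\phi_ah,\qquad\nabla h(a)=-\int(\nabla\phi_a)h,\qquad\phi_a=\phi(\cdot-a).\tag{4.6}$$
Here $\phi$ is a fixed radial bump of small support, multiplied by a bounded constant depending on $z$. By (4.6) and transposition,
$$g(x,y)^2\le\int\big\|\Pi_{\omega_0}G_{\omega_0}(\phi_a,\nabla\phi_a)\big\|^2_{L^2(B(y,2R))}\,da,$$
where $a$ ranges over the points of $B(x,2R)$ at distance at least $2\rho$ from $\omega_0$. By (3.5) and interpolation, $\int_{|x-y|>5R}g(x,y)^4dy\lesssim\eta^{-1/2}$. The last claim follows from the symmetry of $g$. ∎

Define the local error $\Phi_x\in[0,1]$ by $\Phi_x=1$ if $\mathbf 1_x=0$, and otherwise by
$$\Phi_x=\min\big\{1,\ \|1_{B(x,R)}\Pi(G_\omega-G_0)\Pi^*1_{B(x,R)}\|\big\}.$$
The next lemma shows that the wave does not concentrate where this error is large.

**Lemma 4.3.** $\ \mathbb E\int\Phi_xM_x^2\,dx\lesssim(\mathbb E\Phi_0+\varepsilon^{1/4})S^2$.

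*Proof.* By stationarity it suffices to bound $\int\operatorname{Cov}(\Phi_x,|w|_x^2)\,dx$.

Let $b(x,y)=\mathcal P|D_y\Phi_x|$. We have $|D_y\Phi_x|\le\|D_yF_x\|+1_{|x-y|\le3R}$. Apply Lemma 4.2 and Jensen's inequality, and recall that $\mathcal P$ preserves the law of $\omega$. It follows that $\int b^2dy$ (for fixed $x$) and $\int b^2dx$ (for fixed $y$) are $\lesssim\eta^{-1/2}$ with overwhelming probability, and are always at most $\varepsilon^{-C}$.

By (2.1), the integrated covariance is at most
$$\varepsilon\iint\mathbb E\Big[b(x,y)\big(2|w|_x|D_yw|_x+|D_yw|_x^2\big)\Big]dx\,dy.$$
By Cauchy–Schwarz and the second bound in (4.3), the first term is $\lesssim\varepsilon\eta^{-1/4}\eta^{-1/2}S^2$. By Cauchy–Schwarz in $x$ and the third bound, the second term is $\lesssim\varepsilon\eta^{-1/4}\eta^{-1/4}S^2$. ∎

## 5. The local law

**Proposition 5.1.** $\ \mathbb E\Phi_0\lesssim\varepsilon^{1/4}$.

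*Proof.* The operator $\mathbb E[\theta_\omega G_\omega]$ commutes with translations, so it is a Fourier multiplier $m(P)$. We have $|m|\le\eta^{-1}$, and $m$ is continuous by (a).

We will use the following remark. If a random function $h$ is supported within $3\rho$ of $\omega$, then testing against deterministic functions gives
$$\|\mathbb Eh\|\lesssim\varepsilon^{1/2}(\mathbb E\|h\|^2)^{1/2}.\tag{5.1}$$

**Step 1: an equation for $m$.** Take expectations in (4.5). We have $|1-\mathbb E\theta_\omega|\lesssim\varepsilon$. By (4.4) and (5.1), the non-isolated points contribute $\lesssim\varepsilon^{3/2}S\lesssim\varepsilon^{1/2}$ in $L^2$. By the Mecke formula, the isolated points contribute
$$\varepsilon\int\mathbb E\big[\mathbf 1_x[H_0,\theta_x]u_{\omega+x}\big]dx.$$

Insert (4.2) with $\vartheta=\theta_x$. By (3.4), the term containing $(1-\theta_x)\psi$ contributes $\lesssim\varepsilon\eta^{-1/2}$. What remains inside the expectation is
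$$\mathbf 1_x[H_0,\theta_x]\big(\theta_x-G_{\omega+x}[H_0,\theta_x]\big)u=:N_xw.$$
Here $N_x$ is an operator between $L^2$ spaces on $B(x,R)$, and $\|\mathbb EN_x\|\lesssim1$. Lemma 4.2, with $\omega_0=\omega+x$, gives $\mathbb E\int\|D_yN_x\|^2dy\lesssim\eta^{-1/2}$. By (2.1), applied componentwise, and (4.3),
$$\int\big\|\mathbb E[N_xw]-\mathbb EN_x\,\mathbb Ew\big\|^2dx\lesssim\varepsilon^2\eta^{-1/2}\iint\mathbb E|D_yw|_x^2\,dx\,dy\lesssim\varepsilon^{1/2}S^2.$$
Also $\|\mathbb Ew-\Pi\mathbb Ev\|\lesssim\varepsilon^{1/2}S$ by (5.1).

The operator $\int\mathbb EN_x\,\Pi\,dx$ is a Fourier multiplier. Its symbol $\Sigma(p)=\langle e_p,\mathbb EN_0\,\Pi e_p\rangle$ satisfies $|\Sigma|+|\nabla\Sigma|\lesssim1+|p|$. Since $\varepsilon S\lesssim1$ and $\psi$ was arbitrary, we conclude that
$$\sup_p|\mathfrak d(p)m(p)-1|\lesssim\varepsilon^{1/4},\qquad\mathfrak d(p)=p^2/2-z-\varepsilon\Sigma(p).\tag{5.2}$$

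**Step 2: solving it.** On each ray from the origin there is a point $p_*$ with $\operatorname{Re}\mathfrak d(p_*)=0$ and $|p_*^2/2-E|\lesssim\varepsilon$. Write $\mathfrak d(p_*)=-is$. Then $|s|\lesssim\varepsilon$, and (5.2) gives $m(p_*)=i(1+o(1))/s$.

We have $\operatorname{Im}\mathbb EG_\omega\ge0$, and $\|\mathbb EG_\omega-m(P)\|\lesssim\varepsilon^{-1/2}$ by (5.1). This rules out $s<0$. The bound $|m|\le\eta^{-1}$ then gives $s\ge\eta/2$.

Put $z_*=p_*^2/2+is$. Along the ray,
$$\mathfrak d(p)=p^2/2-z_*-\varepsilon(\Sigma(p)-\Sigma(p_*)),\qquad|\Sigma(p)-\Sigma(p_*)|\lesssim|p^2/2-z_*|.$$
So $m(p)$ equals $(p^2/2-z_*)^{-1}$ up to a relative error $\lesssim\varepsilon^{1/4}$.

Now integrate along each ray against a Schwartz function. The relative error costs only a logarithm. The Cauchy transform of a smooth function is Lipschitz in the upper half-plane near $I$, and $|z_*-z|\lesssim\varepsilon$. Hence, for $a,b\in B(0,R+1)$,
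$$\Big|\int\phi_a\,(m(P)-G_0)\phi_b\Big|\lesssim\varepsilon^{1/4}.\tag{5.3}$$

**Step 3: fluctuations.** Let $Z=\mathbf 1_0\int\phi_aG_\omega\phi_b$. By (2.1) and Lemma 4.2, $\operatorname{Var}Z\lesssim\varepsilon\eta^{-1/2}$. By (3.4) and $\mathbb P(\mathbf 1_0=0)\lesssim\varepsilon$,
$$\Big|\mathbb EZ-\int\phi_a\,m(P)\phi_b\Big|\lesssim\varepsilon\eta^{-1/2}.$$

When $\mathbf 1_0=1$, the kernel $k(a,b)$ of $G_\omega-G_0$ solves the free equation in each variable on $B(0,2R)$. By (4.6), $k(a,b)=\int\phi_a(G_\omega-G_0)\phi_b$. With (5.3) this gives $\mathbb E[\mathbf 1_0|k(a,b)|^2]\lesssim\varepsilon^{1/2}$. Finally, (4.6) also gives $\mathbf 1_0\Phi_0\le C\,\mathbf 1_0\|k\|_{L^2(B(0,R+1)^2)}$. ∎

We now identify the wave near an added scatterer. Fix a smooth $\vartheta$ that vanishes on $B(0,1)$ and equals $1$ outside $B(0,2)$. Put
$$\mathcal W(\zeta)=\vartheta-G_\bullet(\zeta)[H_0,\vartheta],\qquad\text{so that}\qquad\varphi_p=\mathcal W(p^2/2+i0)e_p.$$
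We have $\vartheta G_\bullet=G_0(\vartheta+[H_0,\vartheta]G_\bullet)$. Together with (c), this shows that $\mathcal W(\zeta)$ and any fixed number of its $\zeta$-derivatives have norm $\lesssim1$ on $H^1(B(0,R))$. This holds for $\operatorname{Re}\zeta$ in compact subsets of $(0,\infty)$ and $0\le\operatorname{Im}\zeta\le1$.

Let $\mathfrak h=L^2(B(0,R);\mathbb C^{d+1})$ and $\tau_yf=f(y+\cdot)$. Define the $\mathfrak h$-valued symbol
$$\mathfrak m(p)=\beta(p)\,\Pi_\bullet\varphi_p\big|_{B(0,R)}.$$

**Proposition 5.2.**
$$\mathbb E\int\big\|\mathbf 1_y\,\tau_yw_{\omega+y}-(\mathfrak m(P)v)(y)\big\|_{\mathfrak h}^2\,dy\lesssim\varepsilon^{1/4}S^2.$$

*Proof.* We first show that on $\mathcal G_y$,
$$\|\mathbf 1_y\tau_yw_{\omega+y}-\Pi_\bullet\mathcal W(z)\tau_yv\|_{\mathfrak h}^2\lesssim\Phi_yM_y^2+|\psi|_y^2.\tag{5.4}$$
Take $y=0$, and let $c_0$ be a small constant. If $\Phi_0>c_0$, both terms on the left have norm $\lesssim M_0$ by (4.3), and (5.4) follows.

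Suppose $\Phi_0\le c_0$. Then $\mathbf 1_0=1$, and $v=u$ on $B(0,R)$. Let $u'=u_{\omega+0}$, $g=[H_0,\vartheta]u'$ and $\tilde u=\vartheta u'-G_0g$. Since $\vartheta u'=G_\omega(\vartheta\psi+g)$,
$$\tilde u=u+(G_\omega-G_0)g-G_\omega(1-\vartheta)\psi.\tag{5.5}$$
The function $u'-\vartheta\tilde u=(1-\vartheta^2)u'+\vartheta G_0g$ lies in the domain of $H_\bullet$. Applying $H_\bullet-z$ to it gives $(1-\vartheta^2)\psi-[H_0,\vartheta]\tilde u$ on $\Omega_\bullet$. Therefore
$$u'=\mathcal W(z)\tilde u+G_\bullet(1-\vartheta^2)\psi.\tag{5.6}$$

On $B(0,2)$, these two identities give $\|g\|\le C(|w|_0+|\psi|_0+\Phi_0\|g\|)$, with $C$ independent of $\varepsilon$. For small $c_0$ the last term is absorbed. Inserting the resulting bound in (5.5) and (5.6) proves (5.4).

By Lemma 4.3 and Proposition 5.1, the right side of (5.4) has expected integral $\lesssim\varepsilon^{1/4}S^2$.

Finally, $y\mapsto\Pi_\bullet\mathcal W(z)\tau_yv$ is the Fourier multiplier with symbol $\Pi_\bullet\mathcal W(z)e_p$, applied to $v$. This symbol satisfies
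$$\|\Pi_\bullet\mathcal W(z)e_p-\mathfrak m(p)\|_{\mathfrak h}\lesssim|p^2/2-z|.$$
Where $\beta=1$, this is the Lipschitz bound on $\mathcal W$. Elsewhere both terms are $\lesssim1+|p|\le C|p^2/2-z|$. Plancherel's theorem and the last bound in (4.4) finish the proof. ∎

## 6. The evolution of the mean

Let $\psi$, $t$ and $a$ be as in Theorem 1, with $a$ real and $\|a\|_{C^N}\le1$. Note that $t\le1/\eta$.

### 6.1 Test operators

The semigroup $e^{T\mathcal L}$ is a contraction on bounded functions. It conserves $|p|$ and commutes with $\nabla_X$. Let $Z$ be $\partial_{|p|}$ or an infinitesimal rotation in $p$. Then $[Z,\mathcal L]$ is $(Zp)\cdot\nabla_X$ plus an operator of the same form as $\mathcal C$, with a smooth signed kernel. Duhamel's formula and induction give
$$\|\partial_X^\alpha\partial_p^{\alpha'}e^{T\mathcal L}a\|_\infty\le C(1+T)^{|\alpha'|}\qquad(|\alpha|+|\alpha'|\le N).\tag{6.1}$$

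For $0\le s\le t$ put $a_s=e^{\varepsilon(t-s)\mathcal L}a$ and $A_s=\operatorname{Op}(a_s)$. The kernel of $A_s$ is $\check a_s(\varepsilon\frac{x+x'}2,x-x')$, and (6.1) gives
$$|\check a_s(X,x)|\le C(1+|x|/\rho)^{-N},\qquad|\nabla_X\check a_s|\le C.\tag{6.2}$$
The same bounds hold for $\mathcal Ca_s$. Thus $A_s$ and $\operatorname{Op}(\mathcal Ca_s)$ have norm $\lesssim1$. Since $H_0$ is quadratic,
$$\partial_sA_s+i[H_0,A_s]=-\varepsilon\operatorname{Op}(\mathcal Ca_s).\tag{6.3}$$

### 6.2 Short times and an energy cutoff

Apply Duhamel's formula to $\theta_\omega e^{-isH_0}\psi$. A given point lies within $3\rho$ of $\omega$ with probability $\lesssim\varepsilon$, and $\|\psi\|_{H^2}\le C$. Hence
$$\mathbb E\|U_\omega(s)\psi-e^{-isH_0}\psi\|^2\lesssim\varepsilon\qquad(|s|\le\rho).\tag{6.4}$$
Together with (6.3), this proves Theorem 1 for $t\le\rho$. From now on $\rho\le t\le1/\eta$.

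Define
$$\Psi_s=\frac1{2\pi i}\int e^{-isz}\gamma(E)\,G_\omega(z)\psi\,dE=\int_{-\infty}^sk(r)\,U_\omega(s-r)\psi\,dr,\tag{6.5}$$
where $k(r)=e^{\eta r}(2\pi)^{-1}\int e^{-irE}\gamma(E)\,dE$. The function $e^{-\eta r}k(r)$ is a fixed Schwartz function. So the map $\psi\mapsto\Psi_s$ is bounded on $L^2$, uniformly for $s\le1/\eta$.

Factor $U_\omega(s)$ out of the last integral in (6.5), and use (6.4) and $\gamma(H_0)\psi=\psi$. This gives
$$\mathbb E\|\Psi_s-\psi_s\|^2\lesssim\varepsilon\qquad(\rho\le s\le1/\eta).\tag{6.6}$$

We transfer estimates from energy to time by Plancherel's theorem. For any linear map $Y$ independent of $E$,
$$\int_0^{1/\eta}\|Y\Psi_s\|^2ds\le C\int_I\|Yu\|^2dE.\tag{6.7}$$
The same holds for linear expressions in the pair $(u_\omega,u_{\omega+y})$.

### 6.3 The collision term

**Proposition 6.1.** $\ \big|\mathbb E\langle\Psi_t,\operatorname{Op}(a)\Psi_t\rangle-\langle\psi,A_0\psi\rangle\big|\lesssim\varepsilon^{1/16}$.

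*Proof.* Let $\Theta_s=\theta_\omega\Psi_s$ and $f(s)=\langle\Theta_s,A_s\Theta_s\rangle$. We have
$$\partial_s\Theta_s=-iH_0\Theta_s+i[H_0,\theta_\omega]\Psi_s+k(s)\theta_\omega\psi,$$
and $k$ is negligible on $[\rho,t]$. By (6.3), up to a negligible error,
$$f'(s)=-\varepsilon\langle\Theta_s,\operatorname{Op}(\mathcal Ca_s)\Theta_s\rangle+2\operatorname{Im}\langle[H_0,\theta_\omega]\Psi_s,A_s\Theta_s\rangle.\tag{6.8}$$
We show that the two terms cancel. All errors below are measured after taking expectations and integrating over $s\in[\rho,t]$.

*Localization.* Truncate the kernel of $A_s$ to $|x-x'|\le R/2$. By (6.2) this changes the operator by $O(\varepsilon^3)$, if $N$ is large in terms of $\kappa$ and $d$. By (4.4), (6.7) and (4.1), the non-isolated points then contribute $\lesssim\varepsilon^2/\eta$.

Near an isolated point $y$, freeze the first argument of $a_s$ at $\varepsilon y$. The total error is $\lesssim\varepsilon\cdot\varepsilon/\eta$. The point $y$ now contributes $\mathcal Q_{s,\varepsilon y}(\tau_y\Pi_\omega\Psi_s)$, where $\mathcal Q_{s,X}$ is the Hermitian form on $\mathfrak h$ given by
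$$\mathcal Q_{s,X}(\Pi_\bullet h)=2\operatorname{Im}\big\langle[H_0,\theta_\bullet]h,\ a_s^\flat(X,P)\,\theta_\bullet h\big\rangle.$$
The symbol $\flat$ denotes the truncation. This formula makes sense on all of $\mathfrak h$, because $[H_0,\theta_\bullet]h$ and $\theta_\bullet h$ are pointwise linear functions of $\Pi_\bullet h$. Both $\mathcal Q$ and $\nabla_X\mathcal Q$ have norm $\lesssim1$.

*Adding a scatterer.* By the Mecke formula, the expected sum over isolated points is
$$\varepsilon\int\mathbb E\,\mathcal Q_{s,\varepsilon y}\big(\mathbf 1_y\tau_y\Pi_{\omega+y}\Psi_s^{\omega+y}\big)\,dy.$$
By Proposition 5.2, (6.7) and Cauchy–Schwarz, we may replace this by
$$\varepsilon\int\mathbb E\,\mathcal Q_{s,\varepsilon y}\big((\mathfrak m(P)\Theta_s)(y)\big)\,dy.\tag{6.9}$$
The error is $\lesssim\varepsilon(\varepsilon^{1/4}\eta^{-1})^{1/2}\eta^{-1/2}\lesssim\varepsilon^{1/8}$.

*Passing to a symbol.* As a quadratic form in $\Theta_s$, the $y$-integral in (6.9) has kernel
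$$\int\big\langle\check{\mathfrak m}(y-x),\mathcal Q_{s,\varepsilon y}\,\check{\mathfrak m}(y-x')\big\rangle\,dy.$$
Replacing $\varepsilon y$ by $\varepsilon(x+x')/2$ turns this into the kernel of $\operatorname{Op}(c_s)$, where $c_s(X,p)=\mathcal Q_{s,X}(\mathfrak m(p))$. We have $\int(1+|x|)\|\check{\mathfrak m}(x)\|\,dx\lesssim1$. By Schur's test, the replacement changes the operator by $\lesssim\varepsilon$. The total error is $\lesssim\varepsilon^2/\eta$.

*Computing the symbol.* The $p$-derivatives of $\theta_\bullet\varphi_p(x)$ grow at most polynomially in $x$. For large $N$ we may therefore remove the truncation $\flat$. This changes $c_s$, and its $p$-derivatives up to order $d+1$, by $O(\varepsilon^3)$.

Put $g_p=[H_0,\theta_\bullet]\varphi_p$, so that $\theta_\bullet\varphi_p=e_p+G_0(p^2/2+i0)g_p$. Then
$$2\operatorname{Im}\langle g_p,a_s(X,P)\theta_\bullet\varphi_p\rangle=2a_s(X,p)\operatorname{Im}\langle g_p,e_p\rangle+(2\pi)^{1-d}\int|\hat g_p(q)|^2\delta\big(\tfrac{q^2}2-\tfrac{p^2}2\big)a_s(X,q)\,dq.$$
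By (2.3), this expression vanishes when $a_s$ is replaced by $1$. On the energy shell, $\hat g_p(q)=-\mathcal T(q,p)$. So the expression equals $\mathcal Ca_s(X,p)$. Since $\beta=1$ on $\mathcal A$, we get $c_s=\mathcal Ca_s+O(\varepsilon^3)$.

The two terms of (6.8) therefore cancel, and $|\mathbb Ef(t)-\mathbb Ef(\rho)|\lesssim\varepsilon^{1/8}$. By (6.3), (6.4) and (6.6), $|\mathbb Ef(\rho)-\langle\psi,A_0\psi\rangle|\lesssim\varepsilon^{1/2}$.

It remains to remove $\theta_\omega$ at time $t$. The same computation applies with $A_s$ equal to the identity, and gives $|\mathbb E\|\Theta_t\|^2-1|\lesssim\varepsilon^{1/8}$. By (6.6) and $(1-\theta_\omega)^2\le1-\theta_\omega^2$,
$$\mathbb E\|\Psi_t-\Theta_t\|^2\le\mathbb E\big(\|\Psi_t\|^2-\|\Theta_t\|^2\big)\lesssim\varepsilon^{1/8}.\qquad∎$$

## 7. Fluctuations and the proof of Theorem 1

For $\xi\in L^2$ put
$$\alpha_y(\xi;\omega)^2=\int_I|\Pi_\omega G_\omega(E+i\eta)\xi|_y^2\,dE.$$
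This measures the time that the wave spends near $y$. By (a), $\int\alpha_y^2\,dy\lesssim\eta^{-1}\|\xi\|^2$. The next lemma is a form of Kato smoothing.

**Lemma 7.1.** On $\mathcal G_x$, for all $\xi$ and all $\omega'$ as in Proposition 3.1,
$$\alpha_x(\xi;\omega')\lesssim\|\xi\|,\qquad\int_{B(x,L/2)}\alpha_y(\xi;\omega')^6\,dy\lesssim\|\xi\|^6.\tag{7.1}$$
Suppose that $\xi$ is random, $\|\xi\|\lesssim1$, and $y\mapsto|\xi|_y$ has a deterministic majorant of $L^2$ norm at most $\varepsilon^{-C}$. Then
$$\mathbb E\int\alpha_y(\xi;\omega)^4\,dy\lesssim\eta^{-1/2}.\tag{7.2}$$

*Proof.* Let $\sigma=1_{B(x,R)}$, or let $\sigma=h*1_{B(0,R)}$ with $h\ge0$ supported in $B(x,L/2)$ and $\|h\|_{L^{3/2}}\le1$. Put $Y=\sigma^{1/2}\Pi_{\omega'}$ and $G=G_{\omega'}$. By Hölder's inequality and Proposition 3.1, $\|YG(z)Y^*\|\lesssim1$. The resolvent identity then gives
$$\|YG(E+i\eta)G(E'+i\eta)^*Y^*\|\lesssim|E-E'+2i\eta|^{-1}.$$
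By Schur's test on $I$ and the $TT^*$ argument, $\int_I\|YG\xi\|^2dE\lesssim\|\xi\|^2$. This proves (7.1), by duality in $h$.

For (7.2), cover $\mathbb R^d$ by balls $B(x,L/2)$ centred on a lattice of spacing comparable to $L$. Put $\mu_x^2=\int e^{-|x-x'|/L}|\xi(x')|^2dx'$, so that $\sum_x\mu_x^2\lesssim1$.

By (a), the part of $\xi$ outside $B(x,2L)$ contributes a negligible multiple of $\mu_x$ to $\alpha_y$, for $y\in B(x,L/2)$. On $\mathcal G_x$, interpolation between the exponents $2$ and $6$ therefore gives
$$\int_{B(x,L/2)}\alpha_y^4\,dy\lesssim\eta^{-1/2}\mu_x^4.$$
Off $\mathcal G_x$ the integral is at most $\varepsilon^{-C}\mu_x^4$, and we use the deterministic majorant. Summing over $x$ gives (7.2). ∎

**Proposition 7.2.** With $A=\operatorname{Op}(a)$, we have $\operatorname{Var}\langle\Psi_t,A\Psi_t\rangle\lesssim\varepsilon^{1/2}$.

*Proof.* Work on $\mathcal G_y$. Insert (4.2) in (6.5); the cluster cutoff does not depend on $E$. This gives $D_y\Psi_t=r_y+Z_y$, where $\|r_y\|\le C(|\Psi_t|_y+|\psi|_y)$ and
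$$Z_y=-\frac1{2\pi i}\int e^{-itz}\gamma(E)\,G_{\omega+y}[H_0,\vartheta]u\,dE.$$
By transposition and Cauchy–Schwarz,
$$|\langle\xi,Z_y\rangle|\le C\,\alpha_y(\bar\xi;\omega+y)\,\alpha_y(\psi;\omega).$$
By (7.1), it follows that $\|Z_y\|\lesssim\alpha_y(\psi;\omega)\lesssim1$.

Next apply (4.2) with source $\xi$. Use (7.1) for its middle term and Proposition 3.1 for its last term. This gives $\alpha_y(\xi;\omega+y)\lesssim\alpha_y(\xi;\omega)+|\xi|_y$.

Take $\xi=A\Psi_t$, which does not depend on $y$. Expanding the quadratic form,
$$|D_y\langle\Psi_t,A\Psi_t\rangle|\lesssim|\Psi_t|_y+|\psi|_y+|\xi|_y+\alpha_y(\psi;\omega)^2+\alpha_y(\bar\xi;\omega)^2.$$
By (2.4) and (6.2), $\xi$ has a deterministic majorant as required in Lemma 7.1. Now (2.1) and (7.2) give a variance $\lesssim\varepsilon\eta^{-1/2}$. ∎

*Proof of Theorem 1.* By (6.6) and Propositions 6.1 and 7.2, the left side of the inequality in Theorem 1 is $\lesssim\varepsilon^{1/16}$. For $\kappa=\kappa(d)$ small, this is at most $C\varepsilon^{1/20}$.

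It remains to remove the truncation of $W_\omega$ when $V$ takes negative values. Take $W_0=n\|V\|_\infty$. Let $\tilde\Psi$ be (6.5) for the truncated operator. Let $\Psi$ be the last integral in (6.5) for the true operator. The proofs of (6.4) and (6.6) apply to the true operator as well.

The two potentials agree outside the set $\mathcal B$ of points that have more than $n$ points of $\omega$ within distance $1$. Let $\vartheta$ be a unit-scale cutoff that vanishes on $\mathcal B$ and equals $1$ at distance at least $3$ from $\mathcal B$. Cutting off at infinity shows that $\vartheta\tilde\Psi_s$ lies in the domain of the true operator. Hence
$$\vartheta\tilde\Psi_t=\int_{-\infty}^tU_\omega(t-s)\big(k(s)\vartheta\psi+i[H_0,\vartheta]\tilde\Psi_s\big)ds.$$
A ball of radius $R$ meets $\operatorname{supp}(1-\vartheta)$ with probability at most $CR^d\varepsilon^n$. By (2.4), $|\Pi\tilde\Psi_s|_y\le Ce^{\eta s}\Lambda(y)$. Therefore $\mathbb E\|\tilde\Psi_t-\Psi_t\|^2\le C\varepsilon^{n-C(d)}$. Choosing $n=n(d)$ large completes the proof. ∎

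## 8. The kinetic and diffusive limits

We begin with a remark. Let $\chi\in C_c^\infty(\mathbb R^d\setminus\{0\};[0,1])$ be radial and equal to $1$ on $\operatorname{supp}\hat\psi$. Since $\mathcal L\chi=0$, Theorem 1 gives $\mathbb E\|(1-\chi(P))\psi_t\|^2\le C\varepsilon^{1/20}$. So in limit statements we may multiply any observable by $\chi(p)$.

*Proof of Corollary 2.* The hypotheses on $\mu_0$ imply that the momentum distributions of $\psi^\varepsilon$ are asymptotically tight in $\mathbb R^d\setminus\{0\}$. The evolution is a contraction. It therefore suffices to treat $\chi_0(P)\psi^\varepsilon$, where $\chi_0\in C_c^\infty(\mathbb R^d\setminus\{0\})$ is a radial cutoff. By the remark, we may assume that $a$ vanishes near $p=0$. Then $e^{T\mathcal L}a\in C_c^\infty$, and the claim follows from Theorem 1 and the definition of $\mu_0$. ∎

**The collision operator at regular speeds.** On the sphere $|p|=k$, the operator $\mathcal C$ generates a jump process with a smooth kernel $c(p,q)$. Unitarity of the scattering matrix gives $\int c(p,q)\,dq=\int c(q,p)\,dq$, so the uniform measure is invariant.

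The function $\mathcal T(\cdot,p)$ is real analytic on the sphere. At a regular speed it is therefore nonzero almost everywhere. By compactness,
$$\int\min\{c(p,q),c(p',q)\}\,dq\ge c_1>0\quad\text{for all }p,p'.$$
Two copies of the process can thus be coupled at rate $c_1$. So $e^{s\mathcal C}$ converges exponentially, in the supremum norm, to the spherical average.

The set of regular speeds is open, and this convergence is locally uniform on it. Hence $(-\mathcal C)^{-1}$ is bounded on mean-zero functions and depends smoothly on $k$. For a unit vector $e$, the number $e\cdot\mathbf D(k)e$ is the Dirichlet form of the nonconstant function $(-\mathcal C)^{-1}(e\cdot p)$, so it is positive.

Suppose that $V=0$, $|K|>0$ and $\mathcal T(\cdot,p)\equiv0$. Rellich's theorem and unique continuation give $\varphi_p=e_p1_{\mathbb R^d\setminus K}$. This function is not in $H^1_{\rm loc}$, a contradiction. So every speed is regular for such obstacles.

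*Proof of Theorem 3.* Let $\mathcal A$ contain only regular speeds. Let $b$ be smooth with bounded derivatives and supported in $\mathbb R^d\times\mathcal A$. Let $\bar b$ be its average over spheres in $p$, and put
$$h(\tau,Y,p)=e^{\tau\nabla_Y\cdot\mathbf D(|p|)\nabla_Y}\,\bar b(Y,p).$$
Write $b_T(X,p)=b(X/\sqrt T,p)$, and likewise for other symbols. We claim that for $1\le T\le\varepsilon^{-\kappa}$, uniformly in unit vectors $\psi$ with $\operatorname{supp}\hat\psi\subset\mathcal A$,
$$\mathbb E\Big|\langle\psi_{T/\varepsilon},\operatorname{Op}(b_T)\psi_{T/\varepsilon}\rangle-\langle\psi,\operatorname{Op}(h(1)_T)\psi\rangle\Big|\le C\big(\varepsilon^{1/20}+T^{-1/4}\big).\tag{8.1}$$

Let $s_0=T^{1/4}$. By Duhamel's formula and exponential mixing, in the supremum norm,
$$e^{s_0\mathcal L}b_T=e^{s_0\mathcal C}b_T+O(s_0T^{-1/2})=\bar b_T+O(T^{-1/4}).$$
For the remaining time use the Hilbert expansion. Put
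$$h_1=\big((-\mathcal C)^{-1}p\big)\cdot\nabla_Yh,\qquad h_2=(-\mathcal C)^{-1}(p\cdot\nabla_Yh_1-\partial_\tau h).$$
The last argument has spherical mean zero, by the definition of $\mathbf D$. Evaluate $h+T^{-1/2}h_1+T^{-1}h_2$ at $\tau=s/T$ and $Y=X/\sqrt T$. The result solves $\partial_sf=\mathcal Lf$ up to $O(T^{-3/2})$. Since the semigroup is a contraction,
$$\|e^{T\mathcal L}b_T-h(1)_T\|_\infty\le CT^{-1/4}.$$
The semiclassical Calderón–Vaillancourt theorem [Zw, Thm. 4.23] gives $\|\operatorname{Op}(c)\|\le C\|c\|_\infty+C\varepsilon^{1/2}\|c\|_{C^{n(d)}}$. Combining this with (6.1) and Theorem 1 proves (8.1).

Now let $\psi$ be fixed. By density we may assume that $\hat\psi$ has compact support in the open set of regular momenta. For $f\in C_c^\infty$, apply (8.1) to $b=f(Y)\chi(p)$, where $\chi$ is as in the remark and is supported on regular momenta. Since $\psi$ is fixed,
$$\langle\psi,\operatorname{Op}(h(1)_T)\psi\rangle\longrightarrow(2\pi)^{-d}\int h(1,0,p)\,|\hat\psi(p)|^2dp.$$
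This proves the theorem for $f\in C_c^\infty$. The limit is a probability measure and $\|\psi_t\|\le1$, so the convergence extends to all bounded continuous $f$. ∎
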